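# The Shimura correspondence for Siegel modular forms of half-integral weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hecke eigenforms in Kohnen's plus space of Siegel cusp forms of half-integral weight, in every degree $n$ and every weight $k_1\ge\dots\ge k_n>n$. They correspond bijectively to the level one Arthur parameters of $\mathrm{SO}(2n+1)$ satisfying explicit sign conditions. This was known for $n=1$ (Kohnen) and $n=2$ (Ibukiyama's conjectures, proved by Ishimoto). The proof computes the endoscopic transfer from products of odd orthogonal groups to the metaplectic group at the places $\infty$ and $2$. As by-products, we describe the real metaplectic Arthur packets with regular half-integral infinitesimal character, and prove multiplicity one for such infinitesimal characters over totally real fields.

**MSC (2020)** 11F46; 11F37, 11F70, 22E47
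**Keywords** Kohnen plus space, Shimura correspondence, metaplectic group, Arthur packet

## 1. Introduction

Let $\theta(Z)=\sum_{x\in\mathbb Z^n}\exp(2\pi i\,{}^txZx)$ be the theta series on the Siegel upper half-space of degree $n\ge1$. A *weight* is a sequence $k=(k_1\ge\dots\ge k_n)$ in $\frac12+\mathbb Z$. Let $\rho_k$ be the representation of $\mathrm{GL}(n,\mathbb C)$ with highest weight $(k_j-\frac12)_j$. Denote by $\chi_+$ and $\chi_-$ the trivial and nontrivial characters modulo $4$.

For a sign $\sigma$, the *plus space* $S_k^\sigma$ consists of the cusp forms $\Phi$ satisfying
$$\Phi(\gamma Z)=\frac{\theta(\gamma Z)}{\theta(Z)}\,\chi_\sigma(\det D)\,\rho_k(CZ+D)\,\Phi(Z),\qquad \gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in\Gamma_0(4),$$
whose $T$-th Fourier coefficient vanishes unless $\frac14(\sigma T-r\,{}^tr)$ is half-integral for some $r\in\mathbb Z^n$. The choice $\sigma=(-1)^{k_n-1/2}$ is called *Haupt type*, and the other one *Neben type*. The two spaces are also the spaces of holomorphic and skew-holomorphic Jacobi cusp forms of index one.

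The goal of this work is to describe $S_k^\sigma$ as a Hecke module for all $n$ and all $k$ with $k_n>n$. This is the whole range of the holomorphic discrete series. The following was known.

- For $n=1$, Kohnen [Ko80] identified the plus space of Haupt type with $S_{2k-1}(\mathrm{SL}(2,\mathbb Z))$.
- For $n=2$, the answer was conjectured by Ibukiyama [Ib08, Ib14]. Ishimoto [Is20] proved it using the results of Gan–Ichino on $\mathrm{Mp}(4)$ [GI21].
- For larger $n$, particular liftings were constructed by Ikeda–Yamana [IY20] and Hayashida [Ha16], the latter under a non-vanishing hypothesis.
- For all $n$, Gan–Ichino [GI18] decomposed the generic part of the genuine discrete spectrum. W.-W. Li [Li24] obtained a multiplicity formula for all of it from his stabilization of the metaplectic trace formula [Li21].

The local packets in Li's formula are defined by character identities. Their members at the real place are not known in general, so the formula does not by itself say which parameters carry holomorphic forms.

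### 1.1 Main results

Let $\Psi(k)$ be the set of formal sums $\psi=\boxplus_i\,\pi_i[d_i]$ of distinct terms such that:

- $\pi_i$ is a self-dual cuspidal representation of $\mathrm{GL}(m_i)$ over $\mathbb Q$, unramified at every prime;
- $\pi_i$ is symplectic if $d_i$ is odd and orthogonal if $d_i$ is even, and $\sum_i m_id_i=2n$;
- the infinitesimal character of $\psi$ is $\{\pm(k_j-j):1\le j\le n\}$.

Here the infinitesimal character of $\pi[d]$ consists of the numbers $x+\frac{d-1}2-l$, where $x$ runs over that of $\pi$ and $0\le l<d$. Let $I_i$ be the set of $j$ such that $k_j-j$ comes from $\pi_i[d_i]$, and put
$$u_j:=\sigma\cdot(-1)^{k_j-1/2}.$$
We call $\psi$ *$\sigma$-admissible* if the following hold for every $i$:

(a) if $m_i$ is odd, then $d_i=2$ and $u_n=(-1)^{(m_i+1)/2}$;

(b) $\displaystyle\prod_{j\in I_i}u_j=\prod_{l\ne i}\epsilon(\tfrac12,\pi_i\times\pi_l)^{\min(d_i,d_l)}$.

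**Theorem 1.1** (*infra.* Theorem 5.4). *Suppose $k_n>n$. Then*
$$S_k^\sigma=\bigoplus_{\psi\in\Psi(k),\ \sigma\text{-admissible}}\mathbb C\,\Phi_\psi ,$$
*where $\Phi_\psi\neq0$ is a Hecke eigenform having the Satake parameter of $\psi$ at every odd prime. In particular, an eigenform is determined up to a scalar by almost all its eigenvalues.*

Multiplicity one holds at arbitrary level as well. Call an infinitesimal character *regular half-integral* if it is given by $\lambda_1>\dots>\lambda_n>0$ in $\frac12+\mathbb Z$.

**Theorem 1.2** (*infra.* Theorem 5.2). *Let $F$ be totally real. An irreducible genuine representation of $\mathrm{Mp}(2n,\mathbb A_F)$ whose Archimedean components have regular half-integral infinitesimal characters occurs at most once in the discrete spectrum.*

Consequences, including dimension formulas and a table, are given in §6. Weights with $k_n\le n$ are not treated.

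### 1.2 Strategy of the proof

We follow the guiding idea of [Li21]: a question about genuine representations is moved by endoscopic transfer to the linear groups $\mathrm{SO}(2n'+1)\times\mathrm{SO}(2n''+1)$. Globally this has been done in [Li24]. Two local problems remain.

1. **At $\infty$.** We show that transfer commutes with cohomological induction for regular parameters. The packets are then cohomologically induced from Weil representations (Theorem 3.5). This settles the regular half-integral case of a problem raised in the introduction of [Li24].
2. **At $2$.** The covering does not split over $\mathrm{Sp}(2n,\mathbb Z_2)$. We prove a fundamental lemma for the $2^n$-dimensional type that defines the plus space (Proposition 4.3).

The first step is modeled on the work of Adams–Johnson [AJ87] and Mœglin–Renard [MR20] for linear groups. Modules induced from Weil representations were studied by Paul–Pantano–Salamanca-Riba [PPS]. The second step rests on the Hecke algebra isomorphism of Takeda–Wood [TW18], as refined by F. Chen and Li [CL23]. The global bookkeeping follows Chenevier–Renard [CR15] and [Is20].

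Like [GI18, Is20, Li24], our results depend on Arthur's classification [Ar13], whose remaining inputs are supplied by the preprints [AGIKMS, HD26]. We use the results of [Li24] as stated in §2. The preprint [Ch26] is needed only for Theorem 1.2.

### 1.3 Metaplectic features

Two phenomena are absent from the linear case. First, transfer commutes with parabolic induction only up to a central twist. This twist is absorbed by root numbers, which then cancel inside each block of a regular parameter. Secondly, cohomological induction from $\mathrm U(p,q)\times\mathrm{Mp}(2n_0)$ multiplies the sign of the additive character by $(-1)^{p+q}$. The first phenomenon produces the signs $u_j$, and the second enters into condition (a).

### 1.4 Structure of this work

In §2 we collect the required facts about endoscopy. The real packets are determined in §3, and the fundamental lemma is proved in §4. The main theorems are deduced in §5 and illustrated in §6.

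## 2. Preliminaries

This section fixes notation and states the results taken from the literature. In §§2.1–2.3, $F$ is a local field of characteristic zero with a nontrivial additive character $\mathsf e$.

### 2.1 Metaplectic groups

Let $\tilde G_n$ be the eightfold metaplectic covering of $\mathrm{Sp}(2n,F)$. Its genuine representations are the same as those of the twofold covering. We realize the Weil representation $\omega=\omega^+\oplus\omega^-$ on $\mathcal S(F^n)$ so that
$$\omega\begin{pmatrix}1&b\\&1\end{pmatrix}f(x)=\mathsf e({}^txbx)f(x),\qquad \omega(g)f(x)=|\det g|^{1/2}f({}^tgx)\quad(g\in\mathrm{GL}(n,F)).\tag{2.1}$$
This is the normalization of [TW18]. It amounts to rescaling the symplectic form in [Li21, Li24], where that form is arbitrary.

The second formula in (2.1) splits the covering over $\mathrm{GL}(n,F)$. It identifies Levi subgroups with products of general linear groups and one $\tilde G_{n_0}$. Normalized parabolic induction is written $\times$ and $\rtimes$. Identities between representations are understood in the Grothendieck group.

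### 2.2 Transfer of standard characters

An L-parameter for $\tilde G_n$, or for the split $\mathrm{SO}(2n+1)$, is a $2n$-dimensional symplectic representation $\phi$ of the local Langlands group. Its root number $\epsilon(\phi)$ is a sign independent of $\mathsf e$.

Write $H(\rho)=\rho\oplus\rho^\vee$, so that $\epsilon(H(\rho))=\det\rho(-1)$. Let $I(\rho)$ be the standard character of the general linear group with parameter $\rho$.

Every $\phi$ has the form $\phi_0\oplus H(\rho)$ with $\phi_0$ discrete. The stable standard characters $S\Theta_\phi=I(\rho)\rtimes S\Theta_{\phi_0}$ span the stable virtual characters of $\mathrm{SO}(2n+1)$.

Let $\check{\mathcal T}$ be the transfer of stable characters from $\mathrm{SO}(2n'+1)\times\mathrm{SO}(2n''+1)$ to $\tilde G_{n'+n''}$ [Li19, Li21]. Put
$$T(\phi',\phi''):=\epsilon(\phi'')\,\check{\mathcal T}(S\Theta_{\phi'}\otimes S\Theta_{\phi''}).$$

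**Theorem 2.1** ([AB98, GS12, Li19, Luo20]). *Let $\phi=\phi'\oplus\phi''$ be bounded, and let $s$ act by $1$ on $\phi'$ and by $-1$ on $\phi''$. Then $T(\phi',\phi'')=\sum_\eta\eta(s)\pi_{\phi,\eta}$, where $\eta$ runs over the characters of the component group of $\phi$. The $\pi_{\phi,\eta}$ are irreducible and tempered, and they are square-integrable if $\phi$ is discrete.*

**Lemma 2.2.** *We have $T(\phi'\oplus H(\rho'),\phi''\oplus H(\rho''))=I(\rho'\oplus\rho'')\rtimes T(\phi',\phi'')$.*

*Proof.* By [Li21, Proposition 3.8.4], transfer commutes with induction up to translation by $-1$ in the $\mathrm{GL}$-factors of the second orthogonal group. That translation multiplies $I(\rho'')$ by $\det\rho''(-1)=\epsilon(H(\rho''))$. ∎

### 2.3 Arthur packets

Let $r(d)$ be the $d$-dimensional irreducible representation of $\mathrm{SL}(2,\mathbb C)$. For a local Arthur parameter $\psi$, denote by $\mathcal S_\psi$ its component group in $\mathrm{Sp}(2n,\mathbb C)$, and by $s_\psi$ the image of $-1\in\mathrm{SL}(2,\mathbb C)$. An involution $s$ centralizing $\psi$ splits it as $\psi'\oplus\psi''$, with $s=-1$ on $\psi''$. Using Arthur's stable characters, put
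$$T_{\psi,s}:=\epsilon(\psi'')\,\check{\mathcal T}(S\Theta_{\psi'}\otimes S\Theta_{\psi''}).$$
The root number is that of the restriction to the Langlands group.

**Theorem 2.3** ([Li24]). *The character $T_{\psi,s}$ depends only on the image of $s$ in $\mathcal S_\psi$. We have*
$$T_{\psi,s}=\sum_{\chi\in\mathcal S_\psi^\vee}\chi(s_\psi s)\,\pi_{\psi,\chi},$$
*where each $\pi_{\psi,\chi}$ is a finite sum of genuine irreducible representations. Moreover:*

1. *for Archimedean $F$, they have the infinitesimal character of $\psi$;*
2. *if $\psi=\zeta\boxtimes r(2n)$, where $\zeta$ is the quadratic character attached to $c\in F^\times$, then $\pi_{\psi,\pm}$ is the representation $\omega^\pm$ for the additive character $x\mapsto\mathsf e(cx)$;*
3. *in the unramified situation, a spherical constituent has the Satake parameter of $\psi$.*

The packet $\Pi_\psi$ is the multi-set of all constituents of the $\pi_{\psi,\chi}$. For non-Archimedean $F$ and bounded $\psi$, J. Chen [Ch26] proved that it is multiplicity-free.

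### 2.4 The multiplicity formula

Let $F$ be a number field with a fixed character of $\mathbb A_F/F$. A discrete global parameter $\psi=\boxplus_i\pi_i[d_i]$ is defined as in §1.1, without the conditions on ramification and infinitesimal character. The group $\mathcal S_\psi$ has a basis of involutions $z_i$ indexed by the summands.

**Theorem 2.4** ([GI18, Li24]). *The genuine discrete spectrum is $\bigoplus_\psi L^2_\psi$, and $\psi$ is determined by almost all Satake parameters of any constituent of $L^2_\psi$. The space $L^2_\psi$ is the sum of $\bigotimes_v\pi_{\psi_v,\chi_v}$ over the families $(\chi_v)_v$, trivial almost everywhere, such that*
$$\prod_v\chi_v(z_i)=\epsilon(\tfrac12,\pi_i)^{d_i}\prod_{l\ne i}\epsilon(\tfrac12,\pi_i\times\pi_l)^{\min(d_i,d_l)}\quad\text{for all }i.\tag{2.2}$$

The last product is Arthur's sign character in its explicit form; see [CL19, §8.3].

## 3. Arthur packets: Archimedean case

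Let $F=\mathbb R$. We expand both cohomologically induced modules and transfers of stable characters in standard modules, and then compare coefficients. All infinitesimal characters in this section are regular half-integral.

### 3.1 Standard modules

Choose coordinates on the compact Cartan subgroup so that holomorphic forms have positive weights. For a sign $\sigma$, let $\omega_\sigma$ be the Weil representation for $\mathsf e(x)=\exp(2\pi i\sigma x)$. The extreme $K$-types of $\omega_\sigma^+$ and $\omega_\sigma^-$ are $\sigma(\frac12,\dots,\frac12)$ and $\sigma(\frac32,\frac12,\dots,\frac12)$, up to order. Superscripts $\sigma$ will record the choice of $\mathsf e$.

In the splitting (2.1), $\mathrm O(n)$ fixes the Gaussian, whose $K$-type is $\det^{\sigma/2}$. Hence the splittings for $\sigma$ and $-\sigma$ differ by $\operatorname{sgn}\circ\det$.

For $t\ge1$, let $\delta_t$ be the representation of the Weil group induced from $z\mapsto(z/|z|)^t$. Recall that $\delta_t\otimes\operatorname{sgn}\simeq\delta_t$ and $\det\delta_t=\operatorname{sgn}^{t+1}$. For odd $t$ we have $\epsilon(\delta_t)=(-1)^{(t+1)/2}$.

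An L-parameter has the form
$$\phi=\delta_{2\mu_1}\oplus\dots\oplus\delta_{2\mu_f}\oplus H(\rho),\qquad \mu_1>\dots>\mu_f>0,$$
where the summands of $\rho$ have positive exponents. For $y\in\{\pm1\}^f$, let $\pi(\mu,y)$ be the genuine discrete series of $\tilde G_f$ with Harish-Chandra parameter $(y_i\mu_i)_i$. Put
$$X^\sigma(\phi,y):=I(\rho)\rtimes\pi(\mu,y).$$
By the Langlands classification, these form a basis of the Grothendieck group. Moreover
$$X^{-\sigma}(\phi,y)=X^\sigma(\phi\otimes\operatorname{sgn},y).\tag{3.1}$$

In the correspondence of Adams–Barbasch [AB98], as used in [Luo20], the trivial character labels the generic discrete series, namely $y=\sigma(1,-1,1,\dots)$. In general, the label of $\pi(\mu,y)$ takes the value $\sigma y_i(-1)^{i-1}$ on the summand $\delta_{2\mu_i}$. Theorem 2.1 and Lemma 2.2 therefore give
$$T^\sigma(\phi',\phi'')=\sum_y\eta^\sigma_y(\phi'')\,X^\sigma(\phi'\oplus\phi'',y),\qquad \eta_y^\sigma(\phi''):=\prod_{i:\ \delta_{2\mu_i}\subset\phi''}\sigma y_i(-1)^{i-1}.\tag{3.2}$$

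### 3.2 Cohomological induction

Let $t\ge a\ge1$ with $t+a$ even. The *segment* of $\delta_t\boxtimes r(a)$ is
$$\Lambda=\{\lambda_1>\dots>\lambda_a\}=\{\tfrac{t+a-1}2,\dots,\tfrac{t-a+1}2\}.$$
For an involution $w$ of $\{1,\dots,a\}$, let $h(w)$ be its number of $2$-cycles. Put $\ell(w)=\frac12(\operatorname{inv}(w)+h(w))$, where $\operatorname{inv}$ counts inversions, and
$$\phi_w:=\bigoplus_{w(i)=i}\delta_{2\lambda_i}\oplus\bigoplus_{i<w(i)}H\Big(\delta_{\lambda_i+\lambda_{w(i)}}\otimes|\cdot|^{(\lambda_i-\lambda_{w(i)})/2}\Big).$$
A $2$-cycle contributes $(-1)^{\lambda_i+\lambda_{w(i)}+1}$ to the root number. Hence, for every $w$,
$$\epsilon(\phi_w)=\prod_{i=1}^a(-1)^{\lambda_i+1/2}=\epsilon(\delta_t\boxtimes r(a)).\tag{3.3}$$

For $a=p+q$, let $C_q$ be the set of pairs $(w,y)$ in which $y$ assigns signs to the fixed points of $w$, with exactly $q-h(w)$ minus signs.

Let $n=a+n_0$. The element $(1^p,0^{n_0},(-1)^q)$ of the compact Cartan subalgebra defines a $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\mathfrak u$, with Levi subgroup $\mathrm U(p,q)\times\mathrm{Sp}(2n_0,\mathbb R)$.

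Fix an infinitesimal character $\lambda^0$ of $\tilde G_{n_0}$ whose entries are less than $\lambda_a$. There is a unique genuine character $\xi$ of the covering of $\mathrm U(p,q)$ for which cohomological induction carries $\lambda^0$ to $(\Lambda,\lambda^0)$. For $\pi_0$ with infinitesimal character $\lambda^0$, put
$$R_{p,q}(\pi_0):=\mathcal R_{\mathfrak q}^{\dim\mathfrak u\cap\mathfrak k}(\xi\boxtimes\pi_0).$$
This is in the good range. Thus $R_{p,q}$ is exact and preserves irreducibility [KV95, Chapter VIII]. The results of [KV95] apply because the twofold covering is in the Harish-Chandra class.

**Lemma 3.1.** *Put $\sigma_0=(-1)^a\sigma$. Then*
$$R_{p,q}X^{\sigma_0}(\phi_0,y_0)=\sum_{(w,y)\in C_q}(-1)^{pq-\ell(w)}\,X^\sigma\big(\phi_w\oplus\phi_0,(y,y_0)\big).$$

*Proof.* The standard modules $X_{\mathrm U}(w,y)$ of $\mathrm U(p,q)$ with the infinitesimal character of $\xi$ are indexed by $C_q$. Zuckerman's character formula (see [Jo84, AMR18]) reads
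$$\xi=\sum_{(w,y)\in C_q}(-1)^{pq-\ell(w)}X_{\mathrm U}(w,y).$$

In the good range, cohomological induction sends the standard module attached to a character of a Cartan subgroup $TA$ to the standard module attached to the same Cartan subgroup [Vo81, §8.2], [KV95, Chapter XI]. The positive imaginary roots are extended by those in $\mathfrak u$, and the exponent on $A$ is unchanged. The character of $T$ is multiplied by $\bigwedge^{\rm top}(\mathfrak u\cap\mathfrak p)$.

Apply this to $X_{\mathrm U}(w,y)\boxtimes X^{\sigma_0}(\phi_0,y_0)$. The Cartan subgroup is a product of copies of $\mathbb S^1$, $\mathbb C^\times$ and $\mathbb R^\times$.

- The factors $\mathbb S^1$ and $\mathbb C^\times$ are connected, so the data on them are determined by the infinitesimal character and the positive roots. They give the signs $(y,y_0)$ and the two-dimensional summands of $\phi_w\oplus\phi_0$.
- Each factor $\mathbb R^\times$ lies in $\mathrm{Sp}(2n_0,\mathbb R)$, and its element $-1$ has determinant $-1$ in $\mathrm U(n_0)$. As a representation of $\mathrm U(n_0)$, the space $\mathfrak u\cap\mathfrak p$ consists of $p$ copies of the standard representation, $q$ copies of its dual, and trivial summands. Hence the character of $\mathbb R^\times$ is multiplied by $\operatorname{sgn}^{p-q}=\operatorname{sgn}^a$.

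The result is $X^{\sigma_0}(\phi_w\oplus(\phi_0\otimes\operatorname{sgn}^a),(y,y_0))$. Since $\phi_w\otimes\operatorname{sgn}\simeq\phi_w$, we conclude by (3.1). ∎

**Corollary 3.2.** *Each $R_{p,q}$ is injective on the Grothendieck group. The images for distinct $q$ involve disjoint sets of standard modules.*

*Proof.* Since $\Lambda$ lies above $\lambda^0$, a standard module on the right of Lemma 3.1 determines $(w,y,\phi_0,y_0)$, and hence $q$. ∎

### 3.3 The stable side

Call an Arthur parameter *regular* if it has the form
$$\psi=\bigoplus_{j=1}^J\delta_{t_j}\boxtimes r(a_j)\ \oplus\ \zeta\boxtimes r(2m),\qquad \zeta\in\{1,\operatorname{sgn}\},\quad m\ge0,\tag{3.4}$$
where the segments satisfy $\Lambda_1>\dots>\Lambda_J>\{m-\frac12,\dots,\frac12\}$. The group $\mathcal S_\psi$ has the basis $z_1,\dots,z_J$, together with $z_0$ for the last summand when $m>0$.

**Theorem 3.3** ([AJ87, Theorem 8.2], [AMR18]). *Let $\psi=\delta_t\boxtimes r(a)\oplus\psi_0$ be regular, the first summand having the highest segment. If $S\Theta_{\psi_0}=\sum_\phi c(\phi)S\Theta_\phi$, then*
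$$S\Theta_\psi=\sum_{w,\phi}(-1)^{\lfloor a^2/4\rfloor-\ell(w)}\,c(\phi)\,S\Theta_{\phi_w\oplus\phi}.$$

Let us explain how this is read from the references. By [AMR18], $S\Theta_\psi$ is the stable character of Adams–Johnson. They obtain its expansion by pushing forward that of a one-dimensional character of the quasisplit group $\prod_j\mathrm U(a_j)\times\mathrm{SO}(2m+1)$ along the L-embedding. That expansion is a product over the factors. The factor $\mathrm U(a)$ contributes Zuckerman's formula with $pq=\lfloor a^2/4\rfloor$. See also [Ta17, §4.2].

### 3.4 Transfer and cohomological induction

For $0\le q\le a$, define a character $\chi^\sigma_q$ of $\{\pm1\}$ by
$$\chi^\sigma_q(-1)=\sigma^a(-1)^{q+a(a-1)/2}.$$

**Proposition 3.4** (Cf. [MR20]). *Let $\psi$ be as in Theorem 3.3, and let $s=(s_1,s_0)\in\{\pm1\}\times\mathcal S_{\psi_0}$. Then*
$$T^\sigma_{\psi,s}=\sum_{p+q=a}\chi^\sigma_q\big((-1)^{a-1}s_1\big)\,R_{p,q}\big(T^{\sigma_0}_{\psi_0,s_0}\big),\qquad\sigma_0=(-1)^a\sigma.$$

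*Proof.* Split $\psi_0=\psi_0'\oplus\psi_0''$ by $s_0$, and write
$$S\Theta_{\psi_0'}\otimes S\Theta_{\psi_0''}=\sum c(\phi',\phi'')\,S\Theta_{\phi'}\otimes S\Theta_{\phi''}.$$
Put $c^*(\phi',\phi'')=\epsilon(\psi_0'')\epsilon(\phi'')c(\phi',\phi'')$. By (3.2),
$$T^{\sigma_0}_{\psi_0,s_0}=\sum_{\phi',\phi'',y_0}c^*(\phi',\phi'')\,\eta^{\sigma_0}_{y_0}(\phi'')\,X^{\sigma_0}(\phi'\oplus\phi'',y_0).\tag{3.5}$$

Apply Theorem 3.3 to the orthogonal factor that receives $\delta_t\boxtimes r(a)$. This gives
$$T^\sigma_{\psi,s}=\sum_{\phi',\phi'',w}(-1)^{\lfloor a^2/4\rfloor-\ell(w)}c^*(\phi',\phi'')\cdot\begin{cases}T^\sigma(\phi_w\oplus\phi',\phi''),&s_1=1,\\ T^\sigma(\phi',\phi_w\oplus\phi''),&s_1=-1.\end{cases}$$
In the second case, the extra factor $\epsilon(\delta_t\boxtimes r(a))\epsilon(\phi_w)$ equals $1$ by (3.3).

Expand each term by (3.2), writing the signs as $(y,y_0)$, where $(w,y)\in C_q$ for a unique $q$. Put $h=h(w)$. The first $f=a-2h$ discrete summands are those of $\phi_w$.

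Since $f\equiv a\pmod2$, the summands of $\phi''$ contribute $\eta_{y_0}^{\sigma_0}(\phi'')$. When $s_1=-1$, the summands of $\phi_w$ contribute
$$\prod_{i=1}^f\sigma y_i(-1)^{i-1}=\sigma^a(-1)^{q-h+f(f-1)/2}=\chi^\sigma_q(-1),$$
because $f(f-1)/2\equiv a(a-1)/2+h\pmod2$. This sign depends on $(w,y)$ only through $q$.

We may thus sum over $C_q$ by Lemma 3.1, and then over $(\phi',\phi'',y_0)$ by (3.5). We obtain
$$T^\sigma_{\psi,s}=\sum_{p+q=a}(-1)^{\lfloor a^2/4\rfloor-pq}\,\chi_q^\sigma(s_1)\,R_{p,q}\big(T^{\sigma_0}_{\psi_0,s_0}\big).$$
If $a$ is odd, then $pq$ and $\lfloor a^2/4\rfloor$ are both even. If $a$ is even, the first sign is $(-1)^{a/2+q}=\chi_q^\sigma(-1)$. In both cases it equals $\chi_q^\sigma((-1)^{a-1})$. ∎

Let $\psi$ be as in (3.4). Put $b_j=a_1+\dots+a_{j-1}$ and
$$\sigma_\psi:=\sigma\,(-1)^{n-m}\zeta(-1).$$
Take $\mathbf q=(q_j)$ with $0\le q_j\le a_j$, put $p_j=a_j-q_j$, and take a sign $\nu$ (with $\nu=+$ if $m=0$). Define
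$$A(\mathbf q,\nu):=R_{p_1,q_1}\cdots R_{p_J,q_J}\big(\omega^\nu_{\sigma_\psi}\big),$$
where the Weil representation is that of $\tilde G_m$.

**Theorem 3.5.** *For regular $\psi$, the $A(\mathbf q,\nu)$ are irreducible and pairwise inequivalent. They are the members of $\Pi_\psi$, each occurring once. The character of $\mathcal S_\psi$ attached to $A(\mathbf q,\nu)$ is given by*
$$\chi(z_j)=\sigma^{a_j}(-1)^{q_j+a_jb_j+a_j(a_j-1)/2}\quad(1\le j\le J),\qquad\chi(z_0)=\nu.$$

*Proof.* Irreducibility holds in the good range, and inequivalence follows from Corollary 3.2. The component of $s_\psi$ on the $j$-th summand is $(-1)^{a_j-1}$.

Apply Proposition 3.4 repeatedly; at the $j$-th step the sign of the additive character is $\sigma(-1)^{b_j}$. Then apply Theorem 2.3 (2) to the last summand. This gives
$$T^\sigma_{\psi,s}=\sum_{\mathbf q,\nu}\chi_{\mathbf q,\nu}(s_\psi s)\,A(\mathbf q,\nu),$$
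with $\chi_{\mathbf q,\nu}$ as stated. Fourier inversion on $\mathcal S_\psi$ concludes the proof. ∎

### 3.5 Holomorphic discrete series

For $k_n>n$, let $D_k=\pi(\lambda,(1,\dots,1))$ with $\lambda_j=k_j-j$. This is the holomorphic discrete series of lowest $K$-type $k$.

**Corollary 3.6.** *Let $\psi$ be regular with infinitesimal character $\lambda$. Then $D_k\in\Pi_\psi$ if and only if either $m=0$, or $m=1$ and $\zeta(-1)=-u_n$. In that case, let $\chi$ be the attached character. For every irreducible summand $\psi^\flat$ of $\psi$, with basis element $z^\flat$, we have*
$$\chi(z^\flat)\,\epsilon(\psi^\flat)=\prod_{i:\ \lambda_i\text{ comes from }\psi^\flat}u_i.\tag{3.6}$$

*Proof.* The representation $D_k$ is a single standard module, with no $\mathrm{GL}$-factor and no minus sign. By Lemma 3.1 and Corollary 3.2, $A(\mathbf q,\nu)=D_k$ holds exactly when $\mathbf q=0$ and either $m=0$ or $\omega^\nu_{\sigma_\psi}$ is a holomorphic discrete series.

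The extreme $K$-types in §3.1 show that the latter means $m=1$, $\nu=-$ and $\sigma_\psi=1$. If $m=1$ then $k_n=n+\frac12$, so $u_n=\sigma(-1)^n$. Hence $\sigma_\psi=1$ is equivalent to $\zeta(-1)=-u_n$.

For $\mathbf q=0$, Theorem 3.5 gives $\chi(z_j)=\prod_{b_j<i\le b_j+a_j}\sigma(-1)^{i-1}$. Multiply by (3.3) and use $\lambda_i+\frac12+i-1=k_i-\frac12$ to obtain (3.6). For the last summand, $\chi(z_0)\epsilon(\zeta\boxtimes r(2))=-\zeta(-1)=u_n$. ∎

## 4. A fundamental lemma: non-Archimedean case

Let $F=\mathbb Q_p$, where $p=2$ is allowed, and let $\mathsf e$ have conductor $\mathbb Z_p$. We compare the multiplicity of one type of $\tilde G_n$ with the number of spherical vectors on the endoscopic groups.

Let $K=\mathrm{Sp}(2n,\mathbb Z_p)$. Let $\tau_n\subset\omega$ be the space of functions on $\frac12\mathbb Z_p^n/\mathbb Z_p^n$. It is stable under the preimage $\tilde K$ of $K$. Put
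$$\mathbf d(\pi):=\dim\operatorname{Hom}_{\tilde K}(\tau_n,\pi).$$
For odd $p$ this is the dimension of the space of $K$-fixed vectors. For split linear groups, $\mathbf d$ will denote the dimension of the space of vectors fixed by a hyperspecial subgroup. In each case $\mathbf d$ extends linearly to virtual characters.

**Lemma 4.1.** *For $\varrho$ on $\mathrm{GL}(a,\mathbb Q_p)$ and $\pi_0$ on $\tilde G_{n-a}$, we have $\mathbf d(\varrho\rtimes\pi_0)=\mathbf d(\varrho)\,\mathbf d(\pi_0)$.*

*Proof.* Let $P=MU$ be the inducing parabolic subgroup. By the Iwasawa decomposition and Frobenius reciprocity,
$$\operatorname{Hom}_{\tilde K}(\tau_n,\varrho\rtimes\pi_0)=\operatorname{Hom}_{\tilde K\cap\tilde M}\big(\tau_n^{U\cap K},\varrho\boxtimes\pi_0\big).$$
By (2.1), a function in $\tau_n^{U\cap K}$ is supported where $x_i^2\in\mathbb Z_p$ for all $i\le a$. It therefore lies in $\mathbf 1_{\mathbb Z_p^a}\otimes\tau_{n-a}$.

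Conversely, (2.1) shows that $U\cap K$ fixes this space pointwise. The group $\mathrm{GL}(a,\mathbb Z_p)$ acts trivially on it, and the smaller metaplectic factor acts through $\tau_{n-a}$. ∎

**Lemma 4.2.** *If $n\ge1$ and $\pi$ is a genuine square-integrable irreducible representation, then $\mathbf d(\pi)=0$.*

*Proof.* After the substitution $x\mapsto2x$, the restriction of $\tau_n$ to the preimage of an Iwahori subgroup is the type of [TW18] for the Bernstein block of $\omega^+$. That block is equivalent to the Iwahori-spherical block of the split $\mathrm{SO}(2n+1)$.

By [CL23], the equivalence commutes with normalized Jacquet functors, so it preserves square-integrability by Casselman's criterion. Also by [CL23], it matches the idempotent of $(\tilde K,\tau_n)$ with that of a hyperspecial subgroup.

Thus $\mathbf d(\pi)\ne0$ would produce a spherical square-integrable representation of $\mathrm{SO}(2n+1,\mathbb Q_p)$. There is none, by Macdonald's Plancherel formula. ∎

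Call a parameter *unramified* if it is trivial on the inertia group and on Deligne's $\mathrm{SL}(2)$.

**Proposition 4.3** (Cf. [Luo18] for odd $p$). *For every stable virtual character $\Theta$ of $\mathrm{SO}(2n'+1)\times\mathrm{SO}(2n''+1)$, we have $\mathbf d(\check{\mathcal T}\Theta)=\mathbf d(\Theta)$.*

*Proof.* We may take $\Theta=S\Theta_{\phi'}\otimes S\Theta_{\phi''}$. Write $\phi'=\phi'_0\oplus H(\rho')$ and $\phi''=\phi''_0\oplus H(\rho'')$ with $\phi_0'$ and $\phi''_0$ discrete.

We have $\mathbf d(\Theta)=1$ if $\phi'_0=\phi''_0=0$ and $\rho'$, $\rho''$ are unramified, and $\mathbf d(\Theta)=0$ otherwise. In the first case $\epsilon(\phi'')=1$. By Lemmas 2.2 and 4.1, it suffices to show that $\mathbf d(T(\phi'_0,\phi''_0))=0$ whenever $\phi_0:=\phi'_0\oplus\phi''_0$ is nonzero.

By Theorem 2.1, it is enough to show that $\mathbf d$ vanishes on $\sum_\eta\pi_{\phi_0,\eta}=T(\phi_0,0)$. If $\phi_0$ is discrete, this is Lemma 4.2.

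Otherwise $\phi_0=H(\delta)\oplus\phi_1$, with $\delta$ irreducible and symplectic. Then $T(\phi_0,0)=I(\delta)\rtimes T(\phi_1,0)$. Here $I(\delta)$ is a square-integrable representation of $\mathrm{GL}(a)$ with $a\ge2$, hence is not spherical. Apply Lemma 4.1. ∎

**Corollary 4.4.** *Let $\psi$ be a bounded Arthur parameter. Then $\mathbf d(\pi_{\psi,\chi})=1$ if $\psi$ is unramified and $\chi=1$. In all other cases $\mathbf d(\pi_{\psi,\chi})=0$.*

*Proof.* For split odd orthogonal groups, $\mathbf d(S\Theta_\psi)$ is $1$ if $\psi$ is unramified and $0$ otherwise [Ta17, Lemma 4.1.1]. Unramified parameters have root number $1$. By Proposition 4.3, for every $s$, the number $\mathbf d(T_{\psi,s})$ is $1$ if $\psi$ is unramified and $0$ otherwise. Now apply Fourier inversion. ∎

## 5. End of the classification

We insert the local results into Theorem 2.4.

### 5.1 Multiplicity one

**Lemma 5.1.** *Let $F$ be totally real, and let $\psi=\boxplus_i\pi_i[d_i]$ have regular half-integral infinitesimal character at every real place. Then $\psi_v$ is regular for $v\mid\infty$, and $\psi_v$ is bounded for every $v$.*

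*Proof.* Let $v$ be real. As $\pi_{i,v}$ is generic and unitary, its parameter is a sum of terms $\rho\otimes|\cdot|^x$, with $\rho\in\{1,\operatorname{sgn},\delta_1,\delta_2,\dots\}$ and $|\mathrm{Re}\,x|<\frac12$. Half-integrality forces $x\in\frac12\mathbb Z$, so $x=0$.

Half-integrality also forces $t+d_i$ to be even for a term $\delta_t$, and $d_i$ to be even for a character. Regularity forces the segments to be positive and disjoint. It allows at most one character, since each character contributes the entry $\frac12$. Thus $\psi_v$ has the form (3.4).

It follows that $\pi_i$ or $\pi_i\otimes|\det|^{1/2}$ is regular algebraic. It is also essentially self-dual. Hence $\pi_i$ is tempered at all finite places, by [Ca12] and [BLGGT14, Theorem 2.1.1]. ∎

**Theorem 5.2.** *Let $F$ be totally real, and let $\pi$ be a genuine irreducible representation with regular half-integral infinitesimal character at every real place. Then $\pi$ occurs at most once in the discrete spectrum.*

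*Proof.* The representation $\pi$ occurs in at most one $L^2_\psi$. Lemma 5.1 applies to this $\psi$ by Theorem 2.3 (1). By Theorem 2.4, the multiplicity of $\pi$ is at most the product over $v$ of the multiplicities of $\pi_v$ in $\Pi_{\psi_v}$. These are at most $1$, by Theorem 3.5 at the real places and by [Ch26] at the finite places. ∎

In particular, this covers holomorphic Hilbert–Siegel cusp forms of half-integral weight and arbitrary level, provided that $k_n>n$ at each real place.

### 5.2 The plus space

Let $F=\mathbb Q$, and take the character $\mathsf e$ of $\mathbb A/\mathbb Q$ with $\mathsf e_\infty(x)=\exp(2\pi i\sigma x)$. It has conductor $\mathbb Z_p$ at every prime. Let $\tau$ be the tensor product of the local types $\tau_n$, a representation of the preimage $\tilde K_f$ of $\mathrm{Sp}(2n,\hat{\mathbb Z})$.

**Lemma 5.3.** *For $k_n>n$, there is an isomorphism*
$$S_k^\sigma\simeq\operatorname{Hom}_{\tilde G_\infty\times\tilde K_f}\big(D_k\otimes\tau,\ L^2_{\rm disc}\big)$$
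*compatible with the Hecke operators at odd primes.*

*Proof.* For $\mu\in(\frac12\mathbb Z/\mathbb Z)^n$, put $\theta_\mu(Z)=\sum_{x\in\mu+\mathbb Z^n}\exp(2\pi i\,{}^txZx)$. The vector $(\theta_\mu)$ has weight $\frac12$ for the covering of $\mathrm{Sp}(2n,\mathbb Z)$, with a unitary multiplier $\vartheta^+$. Let $\vartheta^-$ be the complex conjugate of $\vartheta^+$.

The map $(h_\mu)\mapsto\sum_\mu h_\mu(4Z)$ is a Hecke-equivariant isomorphism from the cusp forms of weight $k$ and multiplier $\vartheta^\sigma$ onto $S_k^\sigma$. This is the known correspondence with Jacobi forms of index one, the $h_\mu$ being their theta coefficients. See [Ib92, Ha04], and [JF26] for arbitrary weights.

On the other hand, apply the theta distribution to the tensor product of the Gaussian with $\tau$. It produces the $\theta_\mu$ when $\sigma=1$, and their complex conjugates when $\sigma=-1$. By strong approximation, $\tilde K_f$-maps from $\tau$ to automorphic forms therefore correspond to vector-valued forms with multiplier $\vartheta^\sigma$.

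The holomorphic cusp forms of weight $k$ correspond to the lowest $K$-types of the cuspidal copies of $D_k$. Finally, $D_k$ is tempered, so all its copies in the discrete spectrum are cuspidal [Wa84]. ∎

The Satake parameters of an eigenform are understood through this isomorphism.

**Theorem 5.4.** *Let $k_n>n$, and let $\psi$ be a discrete parameter. The part of $S_k^\sigma$ coming from $L^2_\psi$ has dimension $1$ if $\psi\in\Psi(k)$ and $\psi$ is $\sigma$-admissible. Otherwise it is zero.*

*Proof.* By Theorem 2.4 and Lemma 5.3, the dimension is
$$\sum_{(\chi_v)\text{ satisfying (2.2)}}[\pi_{\psi_\infty,\chi_\infty}:D_k]\ \prod_p\mathbf d(\pi_{\psi_p,\chi_p}).$$
It vanishes unless $\psi_\infty$ has the infinitesimal character of $D_k$, which we assume. Then Lemma 5.1 applies.

By Corollary 4.4, a nonzero term requires every $\psi_p$ to be unramified, so that $\psi\in\Psi(k)$. It also requires every $\chi_p$ to be trivial. The product over $p$ is then $1$. By Theorem 3.5, the dimension is thus $1$ if $D_k\in\Pi_{\psi_\infty}$ and its character $\chi_\infty$ satisfies (2.2). Otherwise it is $0$.

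Consider the first condition. A summand $\zeta\boxtimes r(2m)$ with $m>0$ occurs in $\psi_\infty$ exactly when some $m_i$ is odd, and then $d_i=2m$. The central character of this $\pi_i$ is unramified at every prime and quadratic, hence trivial. The other summands of its real parameter are $\delta_t$ with $t$ even, so
$$\zeta(-1)=(-1)^{(m_i-1)/2}.$$
By Corollary 3.6, $D_k\in\Pi_{\psi_\infty}$ is therefore equivalent to (a).

Consider the second condition. Since $\pi_i$ is unramified at every prime, $\epsilon(\frac12,\pi_i)^{d_i}$ is the root number of $\pi_i[d_i]$ at $\infty$. Multiplying (3.6) over the real summands of $\pi_i[d_i]$ gives
$$\chi_\infty(z_i)\,\epsilon(\tfrac12,\pi_i)^{d_i}=\prod_{j\in I_i}u_j.$$
Hence (2.2) is equivalent to (b). ∎

The resulting line has the Satake parameters of $\psi$ at all odd primes, by Theorem 2.3 (3). Distinct parameters are distinguished by almost all their Satake parameters. This completes the proof of Theorem 1.1.

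**Remark 5.5.** The root numbers in (b) are Archimedean. They are computed from
$$\epsilon(\delta_t\otimes\delta_{t'})=(-1)^{\max(t,t')+1},\qquad\epsilon(\delta_t\otimes\zeta)=i^{t+1}.$$
In particular, $\epsilon(\frac12,\pi_i\times\pi_l)=1$ when both factors are symplectic. Admissibility is thus a combinatorial condition on the $d_i$ and the infinitesimal characters of the $\pi_i$.

## 6. Consequences

We now make Theorem 1.1 explicit in the most classical cases, always assuming $k_n>n$.

### 6.1 Isomorphisms and liftings

**Corollary 6.1.** *Suppose that all $k_j$ are congruent modulo $2$, and let $\psi\in\Psi(k)$ have all its $\pi_i$ symplectic. Then $\psi$ always contributes one eigenform of Haupt type. It contributes one of Neben type if and only if $4\mid m_i$ for all $i$.*

*Proof.* All $u_j$ equal $1$ in Haupt type and $-1$ in Neben type. Condition (a) is empty, the right side of (b) is $1$, and $|I_i|=m_id_i/2$ with $d_i$ odd. ∎

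For $n=1$ this is Kohnen's theorem. For $n=2$, cuspidal representations of $\mathrm{GL}(4)$ contribute to both types, whilst pairs of elliptic eigenforms contribute to Haupt type only. This agrees with [Is20].

Now let $k$ be scalar.

- For odd $n$, an elliptic eigenform $f$ of weight $2k-n$ lifts to the eigenform with parameter $f[n]$; cf. [IY20].
- For even $n$, eigenforms $g$ and $f$ of weights $2k-1$ and $2k-n-1$ lift to a nonzero eigenform with parameter $g\boxplus f[n-1]$, unique up to a scalar. This gives the existence of the lifts sought in [Ha16] without a non-vanishing hypothesis. We do not prove that the particular form constructed there is nonzero.

### 6.2 Dimensions

By Remark 5.5, $\dim S_k^\sigma$ is an explicit polynomial in the numbers of level one self-dual cuspidal representations with given infinitesimal characters. Those numbers are computed by the algorithm of [Ta17].

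For example, let $s(w_1,\dots,w_r)$ count the symplectic ones with real parameter $\bigoplus_i\delta_{w_i}$. Take $n=3$, a scalar weight $k\ge\frac92$, and $w=2k-2$. No orthogonal $\pi_i$ can occur: odd $m_i$ would require $k=\frac72$, and an orthogonal representation of $\mathrm{GL}(2)$ has ramified central character. The dimension in Haupt type is therefore
$$\begin{aligned}&s(w,w-2,w-4)+s(w,w-2)s(w-4)+s(w,w-4)s(w-2)\\&\quad+s(w-2,w-4)s(w)+s(w)s(w-2)s(w-4)+s(w-2).\end{aligned}$$

**Corollary 6.2.** *For scalar weights $n<k\le\frac{23}2$, the plus space of Haupt type is zero if $k\le\frac{11}2$. Otherwise its dimension is as follows.*

| $k\backslash n$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| 13/2 | 1 | 0 | 0 | 0 | 0 | 0 | | | | | |
| 15/2 | 0 | 0 | 1 | 0 | 0 | 0 | 0 | | | | |
| 17/2 | 1 | 0 | 0 | 1 | 1 | 0 | 0 | 0 | | | |
| 19/2 | 1 | 1 | 1 | 1 | 1 | 1 | 1 | 0 | 0 | | |
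| 21/2 | 1 | 1 | 2 | 1 | 2 | 2 | 2 | 1 | 1 | 0 | |
| 23/2 | 1 | 1 | 2 | 3 | 4 | 5 | 6 | 4 | 3 | 1 | 1 |

*Proof.* Each $\pi_i$ has motivic weight at most $21$. By [CL19, Theorem F], it is the trivial character or one of the symplectic representations
$$\Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{21},\ \Delta_{19,7},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13}.$$
The subscripts are the $t$ occurring in the real parameter. The trivial character is excluded by (a).

By Corollary 6.1, the dimension is the number of partitions of $\{2k-2,2k-4,\dots,2k-2n\}$ into sets attached to these $\pi[d]$ with $d$ odd. Each subscript $t$ contributes $\{t+d-1,t+d-3,\dots,t-d+1\}$. Enumerating these partitions gives the table. For instance, the six parameters for $k=\frac{23}2$ and $n=7$ are
$$\begin{gathered}\Delta_{15}[7],\qquad \Delta_{21,9}\boxplus\Delta_{15}[5],\qquad\Delta_{21,9}\boxplus\Delta_{19}\boxplus\Delta_{15}[3]\boxplus\Delta_{11},\\ \Delta_{19}[3]\boxplus\Delta_{15}\boxplus\Delta_{11}[3],\qquad\Delta_{21}\boxplus\Delta_{17}[3]\boxplus\Delta_{11}[3],\\ \Delta_{21}\boxplus\Delta_{19}\boxplus\Delta_{17}\boxplus\Delta_{15}\boxplus\Delta_{11}[3].\end{gathered}$$
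∎

**Remark 6.3.** Here is an independent check, not used above. Add $1$, for the constants in degree zero, to the sums of the rows with $2k=15,17,23$. We get $2$, $4$ and $32$. These are the numbers of positive definite even lattices of determinant $2$ in ranks $15$, $17$ and $23$ (see [CL19]), as the theory of theta series would lead one to expect.

## References

- [AB98] J. Adams, D. Barbasch, *Genuine representations of the metaplectic group*, Compositio Math. 113 (1998).
- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [AJ87] J. Adams, J. Johnson, *Endoscopic groups and packets of non-tempered representations*, Compositio Math. 64 (1987).
- [AMR18] N. Arancibia, C. Mœglin, D. Renard, *Paquets d'Arthur des groupes classiques et unitaires*, Ann. Fac. Sci. Toulouse 27 (2018).
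- [Ar13] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.
- [BLGGT14] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
- [Ca12] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).
- [Ch26] J. Chen, *Construction of local Arthur packets for metaplectic groups and the Adams conjecture*, arXiv:2603.11602.
- [CL19] G. Chenevier, J. Lannes, *Automorphic forms and even unimodular lattices*, Springer, 2019.
- [CL23] F. Chen, W.-W. Li, *Intertwining operators in the Takeda–Wood isomorphism*, arXiv:2312.00400.
- [CR15] G. Chenevier, D. Renard, *Level one algebraic cusp forms of classical groups of small rank*, Mem. AMS 237 (2015).
- [GI18] W. T. Gan, A. Ichino, *The Shimura–Waldspurger correspondence for $\mathrm{Mp}_{2n}$*, Ann. of Math. 188 (2018).
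- [GI21] W. T. Gan, A. Ichino, *The automorphic discrete spectrum of $\mathrm{Mp}_4$*, IMRN (2021).
- [GS12] W. T. Gan, G. Savin, *Representations of metaplectic groups I*, Compositio Math. 148 (2012).
- [Ha04] S. Hayashida, *Skew-holomorphic Jacobi forms of index 1 and Siegel modular forms of half-integral weight*, J. Number Theory 106 (2004).
- [Ha16] S. Hayashida, *Lifting from pairs of two elliptic modular forms to Siegel modular forms of half-integral weight of even degree*, arXiv:1412.6590.
- [HD26] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [Ib92] T. Ibukiyama, *On Jacobi forms and Siegel modular forms of half integral weights*, Comment. Math. Univ. St. Paul. 41 (1992).
- [Ib08] T. Ibukiyama, *A conjecture on a Shimura type correspondence for Siegel modular forms, and Harder's conjecture on congruences*, in Modular forms on Schiermonnikoog, 2008.
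- [Ib14] T. Ibukiyama, *Conjectures of Shimura type and of Harder type revisited*, Comment. Math. Univ. St. Pauli 63 (2014).
- [Is20] H. Ishimoto, *Proofs of Ibukiyama's conjectures on Siegel modular forms of half-integral weight and of degree 2*, arXiv:2010.08736.
- [IY20] T. Ikeda, S. Yamana, *On the lifting of Hilbert cusp forms to Hilbert–Siegel cusp forms*, Ann. Sci. ÉNS 53 (2020).
- [JF26] *Jacobi forms and Siegel modular forms of half-integral weight for higher levels*, arXiv:2612.12614.
- [Jo84] J. Johnson, *Lie algebra cohomology and the resolution of certain Harish-Chandra modules*, Math. Ann. 267 (1984).
- [Ko80] W. Kohnen, *Modular forms of half-integral weight on $\Gamma_0(4)$*, Math. Ann. 248 (1980).
- [KV95] A. Knapp, D. Vogan, *Cohomological induction and unitary representations*, Princeton, 1995.
- [Li19] W.-W. Li, *Spectral transfer for metaplectic groups. I. Local character relations*, J. Inst. Math. Jussieu 18 (2019).
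- [Li21] W.-W. Li, *Stabilization of the trace formula for metaplectic groups*, arXiv:2109.06581.
- [Li24] W.-W. Li, *Arthur packets for metaplectic groups*, arXiv:2410.13606.
- [Luo18] C. Luo, *Spherical fundamental lemma for metaplectic groups*, Canad. J. Math. 70 (2018).
- [Luo20] C. Luo, *Endoscopic character identities for metaplectic groups*, J. reine angew. Math. 768 (2020).
- [MR20] C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes classiques réels*, J. Eur. Math. Soc. 22 (2020).
- [PPS] A. Paul, A. Pantano, S. Salamanca-Riba, *The omega-regular unitary dual of the metaplectic group*.
- [Ta17] O. Taïbi, *Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula*, Ann. Sci. ÉNS 50 (2017).
- [TW18] S. Takeda, A. Wood, *Hecke algebra correspondences for the metaplectic group*, Trans. AMS 370 (2018).
- [Vo81] D. Vogan, *Representations of real reductive Lie groups*, Birkhäuser, 1981.
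- [Wa84] N. Wallach, *On the constant term of a square integrable automorphic form*, in Operator algebras and group representations II, 1984.
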